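# Weak Separation and Exact Distances in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For unweighted graphs that exclude a fixed minor, the optimal length of exact distance labels is known to lie between $n^{1/3}$ and $n^{1/2}$, up to logarithmic factors, whenever the class contains all planar graphs. We prove that the exponent is $1/3$ for every such class.

The proof has two parts. We study distance functions through their integer tropical cross-ratios. We show that min-plus products between two weakly separated families of length $k$ can be read from labels of size about $\sqrt k$. We then show that every distance in a minor-free graph, with arbitrary edge lengths, is exactly a minimum of polylogarithmically many shifted distances in one planar graph of near-linear size. The main step is the elimination of vortices.

As a second consequence, weighted minor-free graphs have exact distance oracles with $n^{1+o(1)}$ space and polylogarithmic query time.

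## 1. Introduction

A *distance labeling scheme* gives each vertex of a graph a bit string, so that the distance between two vertices is a function of their two strings alone. For unweighted graphs on $n$ vertices, Gavoille, Peleg, Pérennes and Raz [GPPR] showed that $O(\log^2 n)$ bits suffice for bounded treewidth, and that planar graphs need $\Omega(n^{1/3})$ bits. Together with the separator theorem of [AST], their method gives $O(\sqrt n\log n)$ bits for every class that excludes a fixed minor.

Later work on this gap concerns planar graphs. Gawrychowski and Uznański [GU] removed the logarithm. Abboud, Gawrychowski, Mozes and Weimann [AGMW] showed that the known lower bound technique cannot pass $n^{1/3}$. Rotbart and Weimann [RW] reached $\tilde O(n^{1/3})$ when only the vertices of one face are labeled. For general minor-closed classes we know of no improvement on the separator bound.

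Exact distance *oracles* show an even wider gap. With polylogarithmic query time, planar graphs need only $n^{1+o(1)}$ space [CGL+], while the best bounds we know for $K_h$-minor-free graphs have the form $n^{2-\Theta(1/h)}$ [LW, KZ].

This paper determines both exponents for undirected graphs in every proper minor-closed class. One of our counting arguments has a parallel in the work of Early and Lam [EL], whose terminology we use. They prove a duality between directed distance functions on the hypersimplex and tropical cross-ratios. The sum of the cross-ratios, their *weight*, telescopes to a boundary expression. It counts the columns of a noncrossing tableau and bounds the diameter of a tropical linear space. In our setting, a bound on distances bounds telescoping sums of cross-ratios, and integrality then bounds the number of local shapes of a distance function. No theorem of [EL] is needed in the proofs.

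**Weakly separated families.** The distance functions from the vertices of a planar graph to a path on one face are pairwise weakly separated, in a sense extending that of Leclerc and Zelevinsky [LZ]. This non-alternation property goes back to Li and Parter [LP], and it leaves only quadratically many distance patterns [FMW]. We prove a distributed statement for arbitrary weakly separated families (Theorem 2.7). It uses random sampling in the style of Clarkson and Shor [CS].

**Elimination of vortices.** Weak separation fails in minor-free graphs, because shortest paths can pass each other inside a vortex without meeting. We restore it by covering the metric exactly with a planar one (Theorem 2.4). Cutting along shortest paths follows Thorup [Th] and Abraham and Gavoille [AG], who use it for approximate distances. Unfolding a surface along such cuts is also standard [Ku]. The new ingredient is Proposition 5.4, which replaces a vortex by planar attachments without changing distances to a boundary path.

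### Structure of the paper

Section 2 states the results. Sections 3 and 4 treat weakly separated families. Section 5, which is independent of them, constructs planar covers. Section 6 combines the two parts.

### Outlook

Directed minor-free graphs are not covered, since Lemma 5.5 uses that two shortest paths meet in a single subpath. We have not optimized the logarithmic factors, and we make no claim about construction time.

## 2. Main results

Graphs are finite and undirected, with nonnegative edge lengths. In an *unweighted* graph all lengths are $1$. We break ties among shortest paths by adding generic positive infinitesimals to the lengths, and call the resulting unique shortest paths *geodesics*. Two geodesics are disjoint or meet in a common subpath. We write $[k]=\{1,\dots,k\}$, and logarithms have base $2$.

### 2.1. Distance labels

**Theorem 2.1.** *For every graph $H$, unweighted $H$-minor-free graphs on $n$ vertices have exact distance labels of $O_H(n^{1/3}\log^{15}n)$ bits. If the diameter is at most $D\le n$, then $O_H(\sqrt D\log^{15}n)$ bits suffice.*

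A minor-closed class of unbounded treewidth contains all planar graphs [RS1]. The two bounds of [GPPR] therefore give a classification.

**Corollary 2.2.** *In a proper minor-closed class, the optimal label length is $O(\log^2n)$ if the treewidth is bounded, and is $n^{1/3}$ up to polylogarithmic factors otherwise.*

### 2.2. Planar covers

**Definition 2.3.** A *cover* of $G$ consists of a graph $\hat G$, a map $\pi:V(\hat G)\to V(G)$ that does not increase distances, and a set of *portals* $\Pi(u)\subseteq V(\hat G)$ for each $u\in V(G)$. We require, for all $u,v$,
$$d_G(u,v)=\min_{p\in\Pi(u),\ q\in\Pi(v)}\bigl(d_G(u,\pi p)+d_{\hat G}(p,q)+d_G(\pi q,v)\bigr).\tag{2.1}$$
The *size* of the cover is $|V(\hat G)|$, and its *degree* is $\max_u|\Pi(u)|$.

**Theorem 2.4.** *Every $H$-minor-free graph on $n$ vertices has a planar cover of size $O_H(n\log^3n)$ and degree $O_H(\log^5n)$. If $G$ has integer lengths, so does the cover.*

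By [CGL+], weighted planar graphs on $N$ vertices have exact distance oracles with space $N^{1+o(1)}$ and query time $\log^{2+o(1)}N$. Store such an oracle for $\hat G$, together with the portals and the numbers $d_G(u,\pi p)$. Evaluating (2.1) gives the following.

**Corollary 2.5.** *Weighted $H$-minor-free graphs have exact distance oracles with space $n^{1+o(1)}$ and query time $\log^{12+o(1)}n$.*

### 2.3. Weakly separated profiles

A *profile* of length $k$ is a function $f:[k]\to\mathbb Z$ with $|f(i+1)-f(i)|\le1$. A *step* is a half-integer $x$ between $1$ and $k$, and we put $\partial f(x)=f(x+\frac12)-f(x-\frac12)$.

**Definition 2.6.** The *cross-ratios* of two profiles $f,f'$ are the numbers $\partial f(x)-\partial f'(x)$, in order, followed by $(f-f')(1)-(f-f')(k)$. They sum to zero. The profiles are *weakly separated* if this sequence, read cyclically and ignoring zeros, changes sign at most twice. A family is weakly separated if all its pairs are.

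A *table* is a partial function from a set of *keys* to $\mathbb Z$.

**Theorem 2.7.** *Let $\mathcal U$ and $\mathcal V$ be weakly separated families of profiles of length $k$, and let $N\ge\max(2,k,|\mathcal U|,|\mathcal V|)$. There are tables $\tau_f$ for $f\in\mathcal U$ and $\tau_g$ for $g\in\mathcal V$, each with $O(\sqrt k\log^8N)$ entries, such that*
$$\min_{i\in[k]}\bigl(f(i)+g(i)\bigr)=\min_\kappa\bigl(\tau_f(\kappa)+\tau_g(\kappa)\bigr),$$
*where $\kappa$ runs over the common keys. There are $N^{O(1)}$ keys in all, and each entry is a value of a profile or a sum or difference of two such values.*

No relation between $\mathcal U$ and $\mathcal V$ is assumed.

### 2.4. Hypersimplex case

For $I\subseteq[n]$, put $f_I(i)=|I\cap[i]|$ for $0\le i\le n$. For sets of equal size, Definition 2.6 is the usual weak separation. The directed distance of [EL] counts the moves $e_i-e_{i+1}$ needed to go from $e_I$ to $e_J$ in the hypersimplex. It equals
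$$\sum_i(f_J-f_I)(i)-n\min_i(f_J-f_I)(i).$$
Indeed, if the $i$-th move is used $c_i$ times, then $c_i-c_n=(f_J-f_I)(i)$. The least nonnegative solution is attained, because while $c\neq0$ some move with $c_i$ maximal is available. So, on two weakly separated collections, Theorem 2.7 evaluates the planar basis of [EL] from labels of $\tilde O(\sqrt n)$ bits.

## 3. Cross-ratios of profiles

By repeating last values, we may assume that $k$ is a power of two. A *window* is a dyadic subinterval of $[k]$. The *pattern* of $f$ on a window $W$ is $f|_W$ up to an additive constant.

### 3.1. Profiles of planar graphs

**Lemma 3.1.** *Let $p_1,\dots,p_k$ be a path along a face of a connected unweighted plane graph. The profiles $f_u(i)=d(u,p_i)$ are weakly separated.*

*Proof.* Put $\delta(z)=d(u,z)-d(u',z)$. Suppose that the cross-ratios of $f_u,f_{u'}$ have four sign changes. Choose two local maxima of $\delta$ on the cyclic sequence $(p_i)$, and a minimum on each arc between them. This gives $a,b,a',b'$ in cyclic order with $\delta(a),\delta(a')>\delta(b),\delta(b')$.

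By the triangle inequality, $\delta\ge\delta(a)$ along a shortest path from $u'$ to $a$, and $\delta\le\delta(b)$ along a shortest path from $u$ to $b$. The same holds for $a'$ and $b'$. So there are disjoint paths from $a$ to $a'$ and from $b$ to $b'$, contradicting planarity. ∎

### 3.2. Counting patterns

**Lemma 3.2.** *Let $S$ be weakly separated. Summed over all windows of one size, the number of patterns of members of $S$ is at most $2k+|S|^2$.*

*Proof.* The sum of $\partial f$ over $W$ telescopes to an integer with fewer than $2|W|$ possible values. Two different patterns with the same sum have cross-ratios of both signs in $W$. So the number of patterns on $W$ is at most $2|W|$ plus the number of pairs in $S$ having both signs in $W$. By weak separation, a pair has both signs in at most two of the windows. ∎

### 3.3. Removing lenses

Two profiles form a *lens* in a window $Z$ if their cross-ratios change sign twice on the steps of $Z$.

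**Lemma 3.3.** *Let $\mathcal U$ be weakly separated. For each $f\in\mathcal U$ one can partition $[k]$ into windows, called the blocks of $f$, with two properties. The family $\mathcal U_Z$ of profiles having $Z$ as a block has no lens in $Z$, and $\sum_Z|\mathcal U_Z|=O(|\mathcal U|\log^2N)$.*

*Proof.* For each window $Z$, choose a maximal matching among the pairs that form a lens in $Z$, and mark the matched profiles at $Z$. The blocks of $f$ are the maximal windows at which $f$ is unmarked. Their number is at most one more than the number of marks of $f$. It remains to bound the number of matched lenses.

Orient each lens in $Z$ so that its cross-ratio sequence $\chi$ has signs $+,-,+$ in $Z$. By weak separation, all negative entries of $\chi$ lie in $Z$. Call their total absolute value the *weight* of the lens. It lies between $1$ and $2k$, and it equals the total of the positive entries.

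Fix a window size and a power of two $d$. Let $E$ be the set of matched lenses of this size with weight in $[d,2d)$. It suffices to show that $|E|\le48|\mathcal U|$.

For each lens in $E$, at most one other window of this size carries a total of at least $d$. Select each window with probability $1/2$, and independently call each profile a head or a tail. Keep a lens if its own window is selected, its exceptional window is not, and it is oriented from a tail to a head. Some outcome keeps at least $|E|/16$ lenses.

Suppose that more than $3|\mathcal U|$ are kept, and view them as edges of a graph on $\mathcal U$. Three times in succession, delete at every vertex the edge whose window is rightmost. A surviving edge begins a walk $f_0,\dots,f_4$ whose edges have windows $Z_1<Z_2<Z_3<Z_4$. Orientations alternate along the walk, so the cross-ratio sequence of $f_0,f_4$ is, up to sign,
$$\chi=\chi_1-\chi_2+\chi_3-\chi_4 .$$

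On the steps where $\chi_1<0$, the total of $\chi_1$ is at most $-d$, the total of $\chi_3$ is less than $d$, and $\chi_2,\chi_4\ge0$. Thus $\chi$ has a negative entry in $Z_1$. In the same way it has a positive entry in $Z_2$, a negative entry in $Z_3$ and a positive entry in $Z_4$. This contradicts weak separation. ∎

## 4. Proof of Theorem 2.7

### 4.1. Good windows

Order $\mathcal U_Z$ by comparing the values of $\partial f$ at the last step of $Z$ where they differ, breaking ties arbitrarily. Denote this order by $\prec$. As there are no lenses in $Z$, we have:

$$\text{if } f\prec f',\text{ no positive value of }\partial f'-\partial f\text{ precedes a negative one in }Z.\tag{4.1}$$

Number $\mathcal U_Z$ in this order, so that we may speak of its dyadic intervals. Fix a set $S\subseteq\mathcal U$ and put $S_Z=S\cap\mathcal U_Z$. For $f\in\mathcal U_Z$ and a window $W\subseteq Z$, the *mates* of $f$ on $W$ are the members of $S_Z\setminus\{f\}$ with the same pattern on $W$.

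**Definition 4.1.** The window $W$ is *good* for $f$ if the following hold.

1. The largest mate $a$ of $f$ satisfies $a\succ f$. We call $a$ the *leader*. The largest dyadic interval $T$ of $\mathcal U_Z$ containing $f$ but not $a$ is the *row*.
2. Let $y$ be an endpoint of a window $Y$ with $W\subseteq Y\subseteq Z$. Then some mate $b\in T$ satisfies $\partial b\le\partial f$ either on all steps of $Z$ left of $y$, or on all steps of $Z$ right of $y$. The same holds with $\ge$, possibly for another mate.

All other windows, including those that properly contain a block of $f$, are *bad* for $f$.

A row is the left half of a dyadic interval, and the leader lies in the right half.

**Lemma 4.2.** *If $|\mathcal U|>\sqrt k$, one can choose $S$ so that $\sum_Z|S_Z|=O(\sqrt k\log^2N)$ and at least half of the profiles have $O(\sqrt k\log^4N)$ bad windows.*

*Proof.* Put each profile in $S$ independently with probability $q=\sqrt k/|\mathcal U|$. Let $\beta(f)$ count the bad windows contained in blocks of $f$.

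Fix $W\subseteq Z$ and the class of members of $S_Z$ with a given pattern on $W$. Only its largest member fails condition 1. The other members lie in $O(\log N)$ rows. For a given row, endpoint $y$ and inequality, at most one member fails condition 2. Indeed, two failing members would have cross-ratios of both signs on each side of $y$, and hence form a lens. So $W$ is bad for $O(\log^2N)$ members of the class.

Apply Lemma 3.2 for each size of $Z$ and each size of $W$. This gives
$$\sum_{f\in S}\beta(f)=O\bigl((k+|S|^2)\log^4N\bigr).$$
The number $\beta(f)$ is independent of the event $f\in S$, and $\mathbb E|S|^2\le2k$. Dividing by $q$, we get $\mathbb E\sum_{f\in\mathcal U}\beta(f)=O(|\mathcal U|\sqrt k\log^4N)$.

Lemma 3.3 bounds both $\mathbb E\sum_Z|S_Z|$ and the average number of windows properly containing a block. Markov's inequality finishes the proof. ∎

### 4.2. The leaders needed by one profile

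Fix $Z$ and any profile $g$. For $f\in\mathcal U_Z$, let $m(f)$ be the leftmost minimizer of $f+g$ on $Z$. If $m(f)<m(f')$, then $f-f'$ is larger at $m(f')$ than at $m(f)$. Hence:

$$\text{if } m(f)<m(f'),\text{ then }\partial f(x)>\partial f'(x)\text{ for some step }x\text{ between them.}\tag{4.2}$$

In particular, $m(b)\ge m(e)$ if $\partial b\le\partial e$ to the left of $m(e)$. Likewise $m(b)\le m(e)$ if $\partial b\ge\partial e$ to the right of $m(e)$.

Let $\mathcal W$ be a set of windows of equal size in $Z$. An *item* is a pair $(W,a)$ with $W\in\mathcal W$ for which there is a *witness*: a profile $f\in\mathcal U_Z$ such that $m(f)\in W$ and $W$ is good for $f$ with leader $a$. Different items in one window have different patterns there.

**Lemma 4.3.** *The number of items is $O(|\mathcal W|\log^2N+|S_Z|\log^3N)$.*

*Proof.* At most $|S_Z|$ items have $m(a)\in W$. Reflecting $Z$ preserves (4.1), (4.2) and the conditions of Definition 4.1, so it suffices to count items with $m(a)<\min W$. Choose a witness for each, and give the item the row of its witness. At the cost of a factor $O(\log N)$, we consider only rows of one size.

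*Step 1. Let $(W,a_1)\ne(W,a_2)$ be items, and suppose that the witness $f_1$ of the first satisfies $f_1\prec a_2$. Then $\partial a_2>\partial a_1$ at some step of $W$.*

Otherwise $\partial a_2\le\partial f_1$ on $W$, with strict inequality somewhere. By (4.1), the inequality then holds on all steps left of $\max W$. So $m(a_2)\ge m(f_1)\ge\min W$, a contradiction.

*Step 2. Each window has at most one item in each row.*

Suppose there are two, with witnesses $f_1,f_2$. Then $f_1\prec a_2$ and $f_2\prec a_1$. By Step 1, $\partial a_2-\partial a_1$ takes both signs in $W$. By (4.1) for $f_1\prec a_2$, its negative values come first. By (4.1) for $f_2\prec a_1$, its positive values come first. This is impossible.

We may now denote an item by $(W,T)$, where $T$ is its row. Say that a window $Y\subseteq Z$ *surrounds* $(W,T)$ if the row $T$ has items in windows $W_0<W_1<W<W_2$ inside $Y$, and some window contains $W_1$ and $W$ but not $W_0$.

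*Step 3. At most $\log k+2$ items of a row lie in $Y$ without being surrounded by $Y$.*

Set aside the first and last items of the row in $Y$, and let $W_0$ be the window of the first. Every other item lies in the right half of a window whose left half contains $W_0$. There are at most $\log k$ such right halves. In each, all items after the first are surrounded.

*Step 4. Let $(W,T_1)$ and $(W,T_2)$ be items with $T_1$ before $T_2$. If $Y$ surrounds $(W,T_1)$, then some $b\in S_Z\cap T_2$ has $m(b)\in Y$.*

Let $e_0,e_1,e_2\in T_1$ be the witnesses in the windows $W_0,W_1,W_2$. Let $a_1$ be the leader of $(W,T_1)$, and let $f$ be the witness of $(W,T_2)$. Since both rows are left halves, $T_1$ precedes $a_1$, which precedes $T_2$.

Let $y$ be the left endpoint of a window containing $W_1$ and $W$ but not $W_0$. Then
$$m(e_0)<y\le m(e_1)<m(f).$$
Condition 2 of Definition 4.1 gives a mate $b\in T_2$ of $f$ with $\partial b\le\partial f$ on one side of $y$.

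Suppose this is the left side. By (4.2) and (4.1), $\partial f\le\partial e_0$ to the left of $m(e_0)$. So the same holds for $b$, and $m(b)\ge m(e_0)$.

Suppose it is the right side. By (4.2), some step $x>m(e_1)$ has $\partial b(x)\le\partial f(x)<\partial e_1(x)$. By (4.1), $\partial b\le\partial e_1$ to the left of $x$, and so $m(b)\ge m(e_1)$.

For the upper bound, Step 1 gives a step of $W$ with $\partial b>\partial a_1$. Hence $\partial b\ge\partial a_1$ to the right of $W$. Also $m(a_1)<m(e_2)$ and $e_2\prec a_1$, so (4.2) and (4.1) give $\partial a_1\ge\partial e_2$ to the right of $m(e_2)$. Therefore $m(b)\le m(e_2)$, and $m(b)\in Y$.

*Step 5. The count.*

Every row with an item meets $S_Z$. By Step 3, at most $|S_Z|(\log k+2)$ items are not surrounded by $Z$. Assign to each other item its smallest surrounding window $Y$. By Step 3 applied to the halves of $Y$, each pair $(T,Y)$ receives $O(\log N)$ items.

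For each pair $(W,Y)$, discard the item with the first row among those in $W$ assigned to $Y$. This removes $O(|\mathcal W|\log N)$ items. By Step 4, the pair $(T,Y)$ of any remaining item has some $b\in S_Z\cap T$ with $m(b)\in Y$. There are $O(|S_Z|\log N)$ such pairs. Summing over the sizes of rows proves the lemma. ∎

### 4.3. The tables

Apply Lemmas 3.3 and 4.2 to $\mathcal U$, remove the profiles with few bad windows, and repeat with the rest. After $O(\log N)$ rounds, at most $\sqrt k$ *leftover* profiles remain. Goodness for any other profile refers to the round in which it was removed. Do the same for $\mathcal V$.

A leftover $f$ is itself a key. It has value $0$ in $\tau_f$ and value $\min(f+g)$ in every $\tau_g$. Leftover members of $\mathcal V$ are treated symmetrically.

For any other profile $f$, let $\mathcal W_f$ consist of $[k]$ and the halves of the bad windows of $f$. Then $|\mathcal W_f|=O(\sqrt k\log^4N)$. We make the following entries, and also their counterparts with $\mathcal U$ and $\mathcal V$ exchanged.

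1. If $\{i\}\in\mathcal W_f$, put $\tau_f(i)=f(i)$.
2. If $W\in\mathcal W_f$ is good for $f$ with leader $a$, let $\tau_f(W,a)$ be the constant value of $f-a$ on $W$.
3. Put $\tau_g(W,a)=\min_W(a+g)$ if $W\in\mathcal W_g$ and there is some $f$ for which $W$ is good with leader $a$ and contains the leftmost minimizer of $f+g$.

The counterparts of entries 2 and 3 use a separate set of keys. For every common key, $\tau_f+\tau_g$ is a value of $f+g$.

Now let $i$ be the leftmost minimizer of $f+g$, where neither profile is leftover. If all windows containing $i$ are bad for both, then $i$ is a common key. Otherwise let $W\ni i$ be the largest window that is good for one of them, say for $f$ with leader $a$. Then $W\in\mathcal W_f\cap\mathcal W_g$, and the key $(W,a)$ gives $f(i)+g(i)$.

It remains to count the entries of type 3. Apply Lemma 4.3 for each round, each $Z$ and each size of $W$. A window lies in $O(\log N)$ windows $Z$, so one round contributes
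$$O\Bigl(|\mathcal W_g|\log^3N+\sum_Z|S_Z|\log^4N\Bigr)=O(\sqrt k\log^7N).$$
This proves Theorem 2.7. ∎

## 5. Planar covers

### 5.1. Preliminaries

Every term on the right of (2.1) is at least $d_G(u,v)$. We say that a pair $u,v$ is *served* if some term attains this value. Covers can therefore be assembled as disjoint unions of pieces, each serving some of the pairs. Three observations will be used.

- A cover of a subgraph serves every pair with a shortest path in that subgraph.
- Making $z$ a *hub* means adding an isolated vertex over $z$ as a portal of every vertex under consideration. It serves every pair with a shortest path through $z$.
- A cover of a cover of $G$ is a cover of $G$, and the degrees multiply.

**Definition 5.1.** A *vortex of width $h$* on a sequence $x_1,\dots,x_m$ is a set of edges among these vertices, together with sets $B_i$ of at most $h$ of the vertices. We require that $x_i\in B_i$, and that $B_i$ contains an end of every vortex edge $x_jx_l$ with $j<i<l$. Such an edge *passes over* $x_i$.

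Reversal, concatenation and deletion of vertices preserve this property.

Let $\mathcal S_h$ be the class of graphs $K$ formed from a graph $K_0$ and vortices as follows. The graph $K_0$ is drawn in a compact connected surface of Euler genus at most $h$ with at most $h$ boundary circles, and it meets the boundary only in vertices. The vertices on each circle, in order, carry a vortex of width $h$. We call them *vortex vertices*. Let $\mathcal D_h$ be the subclass in which the surface is a disc. Both classes are closed under subgraphs.

**Theorem 5.2** (Robertson and Seymour [RS2]). *For each $H$ there is an $h$ with the following property. Every $H$-minor-free graph has a tree decomposition of adhesion at most $h$ in which each torso, after deletion of at most $h$ vertices, lies in $\mathcal S_h$.*

The deleted vertices are the *apices*. In the usual statement, a vortex has a path decomposition $(Y_i)$ with $x_i\in Y_i$ and may contain further vertices. To obtain our form, draw each further vertex on the circle just after some $x_i$ whose bag contains it. The bag $Y_i$ meets every edge passing over $x_i$ or over these new neighbors of $x_i$.

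**Lemma 5.3** ([Th, Lemma 2.3], after Lipton and Tarjan). *Let a planar graph have a rooted spanning tree and nonnegative vertex weights. There are three root paths whose removal leaves components of at most half the total weight.*

For a path $P$ in the plane part of $K$, the two *side graphs* $K^L$ and $K^R$ are obtained by deleting the edges attached to internal vertices of $P$ from the right or from the left, respectively. In each, $P$ runs along a face. Suppose that $P$ is a geodesic and that another geodesic contains a vertex $p\in P$. Then each of its two parts, split at $p$, lies in a side graph.

Finally, let $K\in\mathcal S_h$ be connected and have a vortex vertex. The geodesics from all vertices to their nearest vortex vertices form a spanning forest $F\subseteq K_0$. Each tree of $F$ contains exactly one vortex vertex.

### 5.2. Distances to a boundary path

**Proposition 5.4.** *Let $K\in\mathcal D_h$ have $n$ vertices and vortex vertices $x_1,\dots,x_m$. Suppose that between $x_m$ and $x_1$ the boundary of the disc runs along a path $P$ of non-vortex vertices.*

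*There are $O(h\log n)$ plane graphs $J$, each with at most $2n$ vertices and with a copy of $P$ along its outer face. They have maps $\pi$ to $K$ that fix $P$ and do not increase distances. Each $u$ has a set $\Pi(u)$ of $O(h\log^2n)$ vertices in these graphs such that, for all $p\in P$,*
$$d_K(u,p)=\min_{q\in\Pi(u)}\bigl(d_K(u,\pi q)+d_{J}(q,p)\bigr),$$
*where $J$ is the graph containing $q$.*

A *chord* is a geodesic of $K$ that lies in $K_0$ and whose only vortex vertices are its two ends. Consecutive vortex vertices on a geodesic are joined by a vortex edge or by a chord.

**Lemma 5.5.** *Let $Q$ be a chord with ends $x_s,x_t$, and let $j<s<r<t$. A geodesic that visits $x_j$, then $x_r$, and then a vertex of $P$ must meet $B_s\cup B_t$.*

*Proof.* Suppose that it does not. Then none of its vortex edges passes over $x_s$ or $x_t$. In the disc, $Q$ separates $x_r$ from $x_j$ and from $P\setminus Q$. So the geodesic meets $Q$ both before and after $x_r$. Two geodesics meet in a subpath, so $x_r\in Q$, which is impossible. ∎

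We now attach a set $\beta(A)$ of at most $6h$ vortex vertices to each dyadic interval $A$ of indices. If $A=\{y\}$, put $\beta(A)=\{x_y\}$. Otherwise let $\mu$ be the last index in the left half of $A$, and include $B_\mu$. Among all chords with ends $x_s,x_t$ such that $\min A\le s\le\mu<t$, choose one with $s$ least, and include $B_s\cup B_t$ if it exists. Also include the sets given by the mirror image of this construction.

**Lemma 5.6.** *Each vertex $u$ has a list of $O(\log^2n)$ dyadic intervals with the following property. If $x_y$ is the last vortex vertex on a geodesic $\gamma$ from $u$ to a vertex of $P$, then some $A$ in the list contains $y$, and $\gamma$ meets $\beta(A)$.*

*Proof.* Call such an index $y$ an *exit*. For each exit, choose such a geodesic and let $R_y$ be its part from $x_y$ onward. This is a path in $K_0$ from $x_y$ to $P$. We make two claims about geodesics starting at $u$.

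(a) No exit lies strictly between the indices of the ends of a chord on such a geodesic.

(b) No exit lies strictly between the indices of the first vortex vertices of two such geodesics.

Suppose that an exit $y$ violates one of these. Then the chord, or the union of the two initial segments, meets $R_y$ at a non-vortex vertex $z$. Since $z\in R_y$, the last vortex vertex on the geodesic from $u$ to $z$ is $x_y$. But in case (a) that vertex is an end of the chord, and in case (b) there is no such vertex. This proves both claims.

If there are no exits, take the empty list. Otherwise fix the first vortex vertex $x_c$ of some geodesic from $u$, and list $\{c\}$. By symmetry it suffices to treat exits $y>c$.

Let $y_1$ be the least exit greater than $c$, and list $\{y_1\}$. For an exit $y>y_1$, let $A'$ be the largest dyadic interval containing $y$ but not $y_1$. Let $y_2$ be the least exit in $A'$, and list $\{y_2\}$. If $y>y_2$, also list the smallest dyadic interval $A$ containing $y_2$ and $y$. There are $O(\log n)$ possibilities for $A'$, and $O(\log n)$ possibilities for $A$ given $A'$.

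Only the last case needs checking. Let $\mu$ be the last index in the left half of $A$. Since $A\subseteq A'$,
$$y_1<\min A\le y_2\le\mu<y .$$
By (b), the first vortex vertex $x_j$ of $\gamma$ has $j\le y_1$. So $\gamma$ has consecutive vortex vertices $x_r,x_{r'}$ with $r\le\mu<r'$.

If they are joined by a vortex edge, then $\gamma$ meets $B_\mu$. Otherwise they are joined by a chord, and (a) gives $r\ge y_2\ge\min A$. The chord chosen for $A$ therefore exists and satisfies $j<s\le r<t$. If $r=s$, then $\gamma$ meets $B_s$. If $r>s$, Lemma 5.5 applies. ∎

*Proof of Proposition 5.4.* For each dyadic interval $A$ and each $b\in\beta(A)$, create a vertex $(A,b)$ with $\pi(A,b)=b$. Join it to every $x_y$ with $y\in A$ by an edge of length $d_K(b,x_y)$, when this is finite.

Number the elements of each $\beta(A)$. For each size of $A$ and each number, form a graph $J$ from $K_0$ and the corresponding new vertices. Intervals of one size are disjoint, so the new vertices can be drawn outside the disc, leaving $P$ on the outer face.

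Let $\Pi(u)$ consist of one copy of $u$ and all $(A,b)$ with $A$ in the list of $u$. A geodesic from $u$ to $p$ without vortex vertices lies in $K_0$. Any other geodesic contains some $b\in\beta(A)$, no later than its last vortex vertex $x_y$, where $y\in A$ and $A$ is listed. Its length is
$$d_K(u,b)+d_K(b,x_y)+d_{K_0}(x_y,p),$$
and this is attained through the portal $(A,b)$. ∎

### 5.3. Discs

**Proposition 5.7.** *A graph $K\in\mathcal D_h$ on $n$ vertices has a planar cover of size $O_h(n\log^3n)$ and degree $O_h(\log^4n)$.*

*Proof.* We may assume that $K$ is connected. If it has no vortex vertex, it covers itself.

Otherwise add to $K_0$ the path $x_1\cdots x_m$ and a root outside the disc joined to every $x_i$. The graph is still planar, and $F$ extends to a spanning tree. Lemma 5.3 gives at most three geodesics in $F$, each ending at a vortex vertex $x_i$. Remove these paths and their sets $B_i$ from $K$. No remaining vortex edge passes over one of these $x_i$, so its ends are still connected along the added path. Hence every component has at most $n/2$ vertices. We recurse on the components and make the vertices of the sets $B_i$ hubs.

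It remains to serve the pairs whose geodesic avoids the hubs and meets one of the three paths, say $P$ with end $x_i$. Delete $B_i$ from each side graph of $P$, and slit the disc along the deleted side of $P$. The boundary now passes through the surviving vertices among
$$x_{i+1},\dots,x_m,x_1,\dots,x_{i-1}$$
and then runs along $P-x_i$. No edge passes over $x_i$, so the vortex still has width $h$ in this order. Thus Proposition 5.4 applies to both side graphs.

For every ordered pair of the resulting graphs $J$, glue a copy of the first to a copy of the second along $P-x_i$. This gives $O_h(\log^2n)$ planar graphs, each with at most $4n$ vertices. Give $u$ all copies of its portals, $O_h(\log^3n)$ in total. Splitting a geodesic at a vertex of $P$ shows that its ends are served.

The recursion has $O(\log n)$ levels, which gives the stated bounds. ∎

### 5.4. Surfaces

**Proposition 5.8.** *A graph $K\in\mathcal S_h$ on $n$ vertices has a cover of size $O_h(n)$ and degree $O_h(1)$ whose components lie in $\mathcal D_h$.*

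*Proof.* Assume that $K$ is connected, and cap the boundary circles that have no vertices. If no circle remains, cut a hole next to one vertex and regard that vertex as a vortex. Let $\Sigma$ be the resulting surface. Add auxiliary edges along the boundary, and further ones until all faces are discs.

We use a tree–cotree decomposition [Ep]. Choose a spanning tree of the dual graph that crosses no edge of $F$ and no boundary edge. By Euler's formula, exactly $1-\chi(\Sigma)=O(h)$ edges are neither crossed, nor in $F$, nor on the boundary. Let $\Gamma$ consist of these edges and the paths in $F$ from their ends to the boundary.

Cutting $\Sigma$ along these edges and all of $F$ leaves the faces glued along a tree, which is a disc. Regluing the dangling parts of $F$ shows that cutting along $\Gamma$ alone also gives a disc $\Delta$. Now discard the auxiliary edges.

Call the following vertices *corners*: the ends of the $O(h)$ chosen edges, the branch vertices and vortex vertices of $\Gamma$, and the first vertex of each vortex. The corners divide $\Gamma$ into $O(h)$ *segments*, each a single edge or a geodesic. They also make $\Delta$ a polygon. Each segment gives two of its sides, and its other sides are boundary arcs of $\Sigma$.

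Make all corners hubs, together with $B_i$ for each corner $x_i$, and delete the hubs. Each remaining vortex edge has both ends on one side of $\Delta$.

For every sequence of distinct segments, each with a direction of crossing, form a chain of copies of $\Delta$. Consecutive copies are glued along the two sides belonging to the next segment in the sequence. There are $O_h(1)$ chains, each with $O(h)$ copies. Each chain is a disc with all vortex sides on its boundary. Concatenating their vortices gives a graph in $\mathcal D_h$. Let $\Pi(u)$ consist of all copies of $u$.

A geodesic avoiding the hubs meets each segment in at most one subpath, so it crosses each segment at most once. It therefore lifts, with the same length, to one of the chains. ∎

### 5.5. Proof of Theorem 2.4

Assume that $G$ is connected. In the decomposition of Theorem 5.2, choose a bag $Y$ such that every component of $G-Y$ has at most $n/2$ vertices. Give each edge $xy$ of the torso the length $d_G(x,y)$. Make the apices hubs, and let $K\in\mathcal S_h$ be the torso without them.

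A vertex of $K$ is its own portal. A vertex outside $Y$ takes as portals the neighbors in $K$ of its component of $G-Y$. These lie in one adhesion set, so there are at most $h$ of them.

Consider a geodesic that meets $Y$ and avoids the apices. Its first and last vertices in $Y$ are portals of its ends. Between them, each excursion outside $Y$ can be replaced by a torso edge of the same length. So its ends are served. Recurse on the components of $G-Y$, which are again $H$-minor-free.

This gives a cover of size at most $n$ and degree $O_h(\log n)$ whose components lie in $\mathcal S_h$. Compose it with Propositions 5.8 and 5.7. Every length in the construction is a sum of edge lengths of $G$, so integrality is preserved. ∎

## 6. Proof of Theorem 2.1

### 6.1. Short distances in the cover

**Proposition 6.1.** *Let $\hat G$ be a planar graph with $M\geq 2$ vertices and integer lengths, and let $D\ge1$ be an integer. There are labels of $O(\sqrt D\log^{10}(MD))$ bits from which one computes an upper bound on the distance of any two vertices, possibly $\infty$. The bound is exact when the distance is at most $D$.*

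*Proof.* Contract the edges of length zero, keep only the shortest of any parallel edges, and delete the edges longer than $D$. Subdivide the rest to obtain an unweighted planar graph with $O(MD)$ vertices.

For each component $K$, apply Lemma 5.3 to a tree of geodesics. Remove the three paths and recurse. Every shortest path is then contained in some piece $K$ of the recursion and meets one of its three paths $P$. We may take it to be a geodesic of that piece, or else pass to the geodesic and continue the recursion.

Divide $P$ into consecutive subpaths of $D$ vertices, the last possibly shorter. Fix such a subpath $P'$ and an ordered pair of side graphs of $P$. In each of the two side graphs, take the distance profiles along $P'$ of the vertices within distance $D$ of $P'$. Both families are weakly separated by Lemma 3.1, so Theorem 2.7 applies. Each vertex stores its tables and the name of this instance.

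Since $P$ is a shortest path in $K$, a vertex is within distance $D$ of at most four subpaths $P'$. So each vertex takes part in $O(\log(MD))$ instances. Each table has $O(\sqrt D\log^8(MD))$ entries of $O(\log(MD))$ bits.

The decoder returns the least sum over all common instances and keys. Every such sum is the length of a walk. A geodesic of length at most $D$ that meets $P'$ splits there into two paths in side graphs, so its length is attained. ∎

### 6.2. The labels

Let $G$ be unweighted and $H$-minor-free, and let $1\le D\le n$. Take the planar cover of Theorem 2.4. For each portal $p\in\Pi(u)$, the vertex $u$ stores $d_G(u,\pi p)$ and the label of $p$ from Proposition 6.1. This takes $O_H(\sqrt D\log^{15}n)$ bits.

Evaluating (2.1) from these labels never underestimates $d_G(u,v)$. It is exact when $d_G(u,v)\le D$, because the optimal term then has $d_{\hat G}(p,q)\le D$. This proves the second statement of the theorem.

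For the first, take $D=\lceil n^{2/3}\rceil$. A set of $\lceil2(n/D)\ln n\rceil$ independent random vertices misses a given geodesic longer than $D$ with probability at most $n^{-2}$. So some set of this size meets all such geodesics. Each vertex also stores its distances to this set, using $O(n^{1/3}\log^2n)$ bits. The decoder returns the smaller of the estimate from (2.1) and the shortest distance through the set. This is $d_G(u,v)$ for every pair. ∎
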